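\documentclass[reqno,12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Fbar}{\overline{\mathbb F}}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calV}{\mathcal V}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Common zeros and common factors of $E$-functions}
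\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jossen has conjectured that two $E$-functions with a common zero have a common factor. We prove unconditionally that any two non-zero $E$-functions $f$ and $g$ have a common factor $h$ such that $f/h$ and $g/h$ have only $O((\log r)^C)$ common zeros in the disc $|x|\le r$. These exceptional zeros are finite in number when the frequencies of $f$ and $g$ lie in an imaginary quadratic field. Up to exceptional sets of polylogarithmic size, we also obtain the conjectures of Fischler and Rivoal on multiple zeros of $E$-functions and on zeros of Bessel functions.
\end{abstract}

\section{Introduction}

We view $\Qbar$ as a subfield of $\C$. An $E$-function is a series $f(x)=\sum_{n\ge0}a_nx^n/n!$ with algebraic coefficients such that, for some $C>0$:

\smallskip
$(i)$ $f$ is holonomic, that is, annihilated by a non-zero element of $\Qbar(x)[d/dx]$;

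\smallskip
$(ii)$ $a_n$ and its conjugates are at most $C^{n+1}$ in modulus;

\smallskip
$(iii)$ $a_0,\ldots,a_n$ have a common denominator at most $C^{n+1}$.

\smallskip
\noindent These functions go back to Siegel \cite{siegel}. They are entire of exponential type, and they form a differential ring $\calE$ whose units are the functions $\lambda e^{\beta x}$ with $\lambda\in\Qbar^*$, $\beta\in\Qbar$. Their algebraic zeros are well understood: by Beukers \cite{beukers}, a non-zero $E$-function $f$ has finitely many of them, and $f(x)/(x-\xi)\in\calE$ if $\xi$ is one of them. For arbitrary zeros there is the following conjecture, recorded in \cite{fr}.

\begin{conj}[Jossen]\label{conjjossen}
Let $f,g$ be non-zero $E$-functions.
\begin{enumerate}
\item[$(i)$] If $f/g$ is entire, then $g$ divides $f$ in $\calE$.
\item[$(ii)$] If $f$ and $g$ have a common zero, then some non-unit of $\calE$ divides both.
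\end{enumerate}
\end{conj}

Fischler and Rivoal proved $(i)$ when $f=L(g)$ with $L\in\Qbar(x)[d/dx]$; the quotient is then a polynomial \cite[Theorem~1.2]{fr}. Towards $(ii)$, they showed under Schanuel's conjecture that the common zeros in $\C^*$ of two exponential polynomials over $\Qbar$ are those of their gcd \cite[Theorem~1.7]{fr}. They derived the analogue for $E$-functions from three further conjectures \cite[Theorem~6.3]{fr}.

For exponential polynomials, $(ii)$ is close to Shapiro's conjecture that coprime exponential sums have finitely many common zeros, which is known under Schanuel's conjecture \cite{dmt,de}. Unconditionally, Yao \cite{yao} has recently proved that two coprime functions $\sum_iP_i(x)e^{\beta_ix}$ have $O((\log r)^C)$ common zeros of modulus at most $r$. As reported there, Binyamini had noticed this for exponential sums. The proof relies on point counting for Pfaffian functions \cite{bnz}, which does not cover the divergent expansions of general $E$-functions at infinity. The same limitation appears in the work of Binyamini, Kiro, Kozma and Pila \cite{bkkp} on algebraic relations between zeros of a Bessel function $J_\alpha$: their bound is polylogarithmic when $J_\alpha$ is elementary, and $O(r^\varepsilon)$ otherwise.

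\medskip

Let us call a set $Z\subset\C$ {\em sparse} if, for some $C>0$,
$$
\#\{\xi\in Z,\ |\xi|\le r\}=O\big((\log r)^C\big)\qquad(r\to+\infty).
$$
Our main result assumes no conjecture and applies to all $E$-functions.

\begin{theo}\label{thmain}
Let $f,g$ be non-zero $E$-functions. There exists an $E$-function $h$ such that $f/h$ and $g/h$ are $E$-functions whose common zeros form a sparse set of transcendental numbers.
\end{theo}

Thus $\ord_\xi h=\min(\ord_\xi f,\ord_\xi g)$ for all $\xi$ outside a sparse set. In particular, the conclusion of Conjecture~\ref{conjjossen}$(ii)$ holds whenever the set of common zeros is not sparse.

For a large class of $E$-functions the exceptional set is finite. We call $\beta$ a {\em frequency} of $f$ if the minimal differential equation of $f$ has a formal solution $e^{\beta x}\varphi(x)$ with $0\ne\varphi\in\C((x^{-1/q}))[\log x]$ for some $q\geq1$.

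\begin{theo}\label{thfinite}
Let $\calV\subset\Qbar$ be a $\Q$-vector space in which any two $\R$-collinear elements are $\Q$-collinear, for instance an imaginary quadratic field. If the frequencies of $f$ and $g$ lie in $\calV$, then in Theorem~\ref{thmain} one can choose $h$ so that $f/h$ and $g/h$ have finitely many common zeros.
\end{theo}

With $\calV=\Q(i)$, this covers all polynomials over $\Qbar$ in $x$ and the functions $e^{cx}$, ${}_pF_p(cx)$ and $j_\alpha(cx)$, with rational parameters and $c\in\Q(i)$. Here $j_\alpha(x)=\Gamma(\alpha+1)x^{-\alpha}J_\alpha(x)$.

\medskip

A first consequence of Theorem~\ref{thmain} concerns quotients. It includes part $(i)$ of Jossen's conjecture.

\begin{coro}\label{corquo}
Let $f,g$ be $E$-functions with $g\neq0$.
\begin{enumerate}
\item[$(i)$] If the set of poles of $f/g$ is sparse, then $pf/g\in\calE$ for some non-zero $p\in\Qbar[x]$. If moreover no pole is algebraic, then $f/g\in\calE$.
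\item[$(ii)$] If $g$ is irreducible in $\calE$ and does not divide $f$, then the common zeros of $f$ and $g$ form a sparse set.
\end{enumerate}
\end{coro}

This weakens the hypothesis of \cite[Theorem~1.2]{fr}. Indeed, together with that theorem it shows that $L(g)/g$ is a rational function as soon as its poles are sparse. If $g$ is irreducible, it is even enough that $L(g)$ vanishes on a non-sparse set of zeros of $g$.

The next result is \cite[Conjecture~1.4]{fr}, up to a sparse set.

\begin{theo}\label{thmult}
Every non-zero $E$-function $f$ is a product $g_1g_2^2\cdots g_M^M$, with $g_j\in\calE$, such that outside a sparse set the zeros of $g_j$ are simple and are exactly the zeros of $f$ of multiplicity~$j$.

If the zeros of $f$ whose multiplicity is not divisible by $m$ form a sparse set, then $f=pg^m$ with $p\in\Qbar[x]$ and $g\in\calE$.
\end{theo}

In particular, $f$ is an $m$-th power in $\calE$ if all its zeros have multiplicity $m$. In \cite[Theorem~1.5]{fr} this was obtained for globally bounded $f\in\Q[[x]]$ of differential order at most $m+1$.

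Finally, we prove \cite[Conjecture~1.10]{fr} with a non-sparse set of common zeros in place of a single one.

\begin{theo}\label{thbessel}
Let $\alpha\in\Q$ be neither $\pm1/2$ nor a negative integer. Any $E$-function that vanishes on a non-sparse set of zeros of $j_\alpha$ is divisible by $j_\alpha$ in $\calE$.
\end{theo}

We do not prove part $(ii)$ of Jossen's conjecture in full, and we do not compute the exponent $C$, which may depend on $f$ and $g$. As explained at the end of the paper, finiteness of the exceptional set in general would imply Shapiro's conjecture over $\Qbar$. Its emptiness would imply the algebraic independence of $\log2$ and $2^{\sqrt2}$.

\medskip

As in \cite{yao,bkkp}, we attach an integer vector to each zero and play these vectors against a statement of Ax--Schanuel type. However, we use no o-minimal counting theorem. We show directly that too many approximate common zeros produce a derivation on a finitely generated subfield of $\C$, and that no such derivation exists. The use of the box principle in point counting is due to Wilkie \cite{wilkie} and, for approximate points, to Habegger \cite{habegger}. The need to control nearby solutions of the differential equations, and not only the given one, already appears in Binyamini's work on foliations \cite{binyamini}.

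The paper is organized as follows. We construct $h$ in \S\ref{secfactor}. In \S\ref{secray} we prove Theorem~\ref{thfinite} and reduce Theorem~\ref{thmain} to a counting statement. The latter is proved in \S\ref{seccount}, using the functional transcendence result of \S\ref{secfunc}. The remaining statements are deduced in \S\ref{secappl}.

\section{Common factors of $E$-functions}\label{secfactor}

Fix finitely many $E$-functions. We apply André's theorems on $E$-operators \cite[Théorèmes~4.2 and~4.3]{andre} and take a direct sum of companion systems. This shows that our functions are coordinates of solutions of a system $Y'=AY$, where $A$ has entries in $\Qbar[1/x]$, with the following properties. Here $z=x^{1/q}$ for a suitable $q\ge1$.
\begin{itemize}
\item There is a fundamental matrix $Y$ with entries in $\calE[z^{\pm1},\log x]$.
\item There is a formal fundamental matrix $\Phi e^{\Delta x}$, where $\Delta$ is diagonal with algebraic entries. The entries of $\Phi$ are polynomials in $z^{\pm1}$ and $\log x$, whose coefficients are series in $\Qbar[[1/x]]$ that are $1$-summable in all directions but finitely many.
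\end{itemize}
Computing the trace of $A$ from these two matrices gives $\det Y=cz^ae^{({\rm tr}\,\Delta)x}$ with $c\in\Qbar^*$ and $a\in\Z$. Let $\Lambda$ be the group generated by the entries of $\Delta$, and put
$$
R=\Qbar\big[z^{\pm1},\,Y,\,e^{\beta x}\ (\beta\in\Lambda)\big]\subset\Qbar((z))[\log x],\qquad K=\Qbar(z),\qquad R_K=K\cdot R.
$$
The ring $R$ contains the given $E$-functions, and $R_K$ is a Picard--Vessiot ring over $K$. Let $G$ be its Galois group. We recall from \cite[Chapter~1]{vdps} that $R_K$ has no non-trivial differential ideal and that its spectrum is a $G$-torsor. These facts persist when the constants are extended to $\C$.

The group $G$ is connected. Indeed, an element of ${\rm Frac}\,R$ is meromorphic on the universal cover of $\C^*$. If it is algebraic over $K$, it is therefore a rational function of some root of $x$, and it lies in $K$ because it lies in $\Qbar((z))(\log x)$.

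Two non-zero elements of $R$, or of $R_K$, are called {\em coprime} if no prime ideal of height one contains both. The aim of this section is the following result.

\begin{prop}\label{propfactor}
Let $f,g\in R\cap\calE$ be non-zero. There exist $h\in\calE$ and $m\ge1$ such that $f/h,g/h\in\calE$, $h^m\in R$, and $(f/h)^m$, $(g/h)^m$ are coprime elements of $R$.
\end{prop}

\subsection{Ideals of $R$}

\begin{lem}\label{lemring}
The ring $R$ is smooth over $\Qbar[z^{\pm1}]$, and every invertible ideal of $R$ has a principal power. If $F\in R\setminus\{0\}$ generates the $m$-th power of an ideal, then the $m$-th roots of $F$ are holonomic.
\end{lem}

\begin{proof}
Embed the complex variety defined by $R$ in some $\C^*\times\C^s$, using as coordinates $z$, the entries of $Y$, and the $e^{\pm\beta x}$ with $\beta$ in a basis of $\Lambda$. It is invariant under the vector field $d/dx$, which is linear in the last $s$ coordinates and has no singularity over $\C^*$. The flow therefore identifies it, locally over $\C^*$, with a product, and all its fibres are linearly isomorphic. The generic fibre is a $G$-torsor, so it is smooth and geometrically irreducible. Hence all fibres are smooth and irreducible. Thus $R$ is smooth over $\Qbar[z^{\pm1}]$, and $z-z_0$ is prime in $R$ for every $z_0\in\Qbar^*$. It follows that $R$ and $R_K$ have the same class group.

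Over $\Kbar$ the torsor is trivial: $\Kbar\otimes_KR_K\simeq\Kbar[G]$. There is a finite covering of connected groups $\widetilde G\to G$ over $\Qbar$ such that $\Kbar[\widetilde G]$ is factorial \cite[Proposition~4.6]{kklv}; one replaces the reductive part of $G$ by the product of a torus and a simply connected semisimple group. An invertible ideal of $R_K$ becomes principal in $\Kbar[\widetilde G]$. Taking the norm to $\Kbar[G]$, and then the norm from a finite extension of $K$ down to $K$, we see that one of its powers is principal.

The derivation of $\Kbar[G]=\Kbar\otimes\Qbar[G]$ commutes with $G$. So it is the sum of the coefficientwise derivation and of an invariant vector field defined over $\Kbar$, and the same holds for its unique extension to $\Kbar[\widetilde G]$. Now $\Qbar[\widetilde G]$ is a union of finite-dimensional spaces stable under translations, so that all elements of $\Kbar[\widetilde G]$ are holonomic. Moreover a unit $u$ of $\Kbar[\widetilde G]$ is the product of a character and an element of $\Kbar^*$, whence $u'/u\in\Kbar$. Under the last assumption of the lemma, $F=uw^m$ with $w\in\Kbar[\widetilde G]$ and $u$ a unit, and $u^{1/m}w$ is holonomic.
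\end{proof}

\subsection{Extraction of roots}

\begin{lem}\label{lemroot}
Let $F\in R\cap\calE$ satisfy $F(0)=1$ and generate the $m$-th power of an ideal of $R$. Then $F^{1/m}=\sum_{k\ge0}b_kx^k/k!$, with $b_0=1$, is an $E$-function.
\end{lem}

\begin{proof}
The series $F^{1/m}$ is holonomic by Lemma~\ref{lemring}, and its coefficients lie in a number field, of degree $\kappa$ say. We shall use twice the following remark: if a ring homomorphism from $R$ to a discrete valuation ring does not kill $F$, then the image of $F$ has valuation divisible by $m$.

Let $\iota$ be an automorphism of $\Qbar$, acting on coefficients. The remark applies to the map that sends $u\in R$ to a germ of $\iota(u)$ at a given point of $\C^*$. Hence $\iota(F^{1/m})=\iota(F)^{1/m}$ is entire, and it is of exponential type. This gives condition $(ii)$ in the definition of $E$-functions.

To bound the denominators, we apply Newton's method on $p$-adic discs. Write $R=\Qbar[z^{\pm1}][u_1,\ldots,u_s]$ with $u_i\in\calE[z,\log x]$, and let $I=(P_1,\ldots,P_e)\subset\Qbar[z^{\pm1}][U_1,\ldots,U_s]$ be the ideal of relations. By smoothness, the projection $\Qbar[z^{\pm1}][U]/I^2\to R$ has a section. This provides a polynomial map $\calN=(\calN_1,\ldots,\calN_s)$ and identities
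\begin{equation}\label{eqnewton}
\calN_i=U_i+\sum_jA_{ij}P_j,\qquad P_j\circ\calN=\sum_{k,l}B_{jkl}P_kP_l
\end{equation}
in $\Qbar[z^{\pm1}][U]$. Write also $F=P_0(u)$. Let $d\ge1$ bound the degrees in $U$, and the absolute values of the exponents of $z$, in all the polynomials $P_j$ ($j\geq0$), $A_{ij}$ and $B_{jkl}$. Let $\delta$ be a common denominator of their coefficients. Substituting $0$ for $\log x$ in $u$, we get $u^0\in\calE[z]^s$ with $P_0(u^0)=F$ and $P_j(u^0)=0$ for $j\ge1$.

Let $n\ge4d$ and $N=qn$, and let $v_0$ be the truncation of $u^0$ modulo $z^N$. Let $d_n\le C^{n+1}$ be a common denominator of the coefficients $a_0,\ldots,a_n$ of the finitely many $E$-functions occurring in $u^0$. Fix a prime $p$ and an embedding of $\Qbar$ into $\C_p$, and write $\|\sum c_kz^k\|_\rho=\sup_k|c_k|_p\rho^k$. Put
$$
\rho_0=p^{-1/(q(p-1))},\qquad M=|\delta d_n^d|_p^{-1}\rho_0^{-d}>1,\qquad t=M^{-5/N},\qquad\rho=t\rho_0.
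$$
We have $\|v_0\|_{\rho_0}\le|d_n|_p^{-1}$. If $\|v\|_\rho\le|d_n|_p^{-1}$, then the values at $v$ of all the $P_j$, $A_{ij}$, $B_{jkl}$ have norm at most $Mt^{-d}$ on the radius $\rho$.

Define $v_{i+1}=\calN(v_i)$ and $\eta_i=Mt^{-d}\max_{j\ge1}\|P_j(v_i)\|_\rho$. For $j\ge1$, $P_j(v_0)$ is divisible by $z^{N-d}$ and $\|P_j(v_0)\|_{\rho_0}\le M$. Hence $\eta_0\le M^2t^{N-2d}<1$. By induction, \eqref{eqnewton} gives
$$
\|v_{i+1}-v_i\|_\rho\le\eta_i,\qquad\eta_{i+1}\le\eta_i^2,\qquad z^{N-d}\mid P_j(v_i),\qquad z^{N-2d}\mid v_{i+1}-v_i.
$$
So $v_i$ converges to a vector $v$, analytic on $|z|_p\le\rho$, that annihilates $I$. The function $\widetilde F=P_0(v)$ is congruent to $F$ modulo $z^{N-3d}$, and $\|\widetilde F\|_\rho\le Mt^{-d}$.

By the initial remark, applied to the homomorphism $u\mapsto v$, all zeros of $\widetilde F$ in this disc have multiplicity divisible by $m$. The Weierstrass preparation theorem gives $\widetilde F=\Pi^mw$, where $\Pi$ is a polynomial, $\Pi(0)=w(0)=1$ and $\|w-1\|_\rho<1$. Since $m^{2k}\binom{1/m}{k}\in\Z$, the series $w^{1/m}$ has norm at most $1$ on the radius $|m|_p^2\rho$. Therefore $\widetilde F^{1/m}$ has norm at most $Mt^{-d}$ on that radius. For $k<n-3d$ we deduce
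$$
|b_k|_p\le|k!|_p\,p^{k/(p-1)}\,|m|_p^{-2N}M^6.
$$
Let $s_p(k)$ be the sum of the digits of $k$ in base $p$. The number $b'_k=m^{2N}(\delta d_n^d)^6b_k$ thus satisfies
$$
|b'_k|_p\le p^{(s_p(k)+6d)/(p-1)}.
$$
For a suitable integer $C_1$ independent of $n$ and for $p>C_1n$, the exponent is less than $1/\kappa$, which forces $|b'_k|_p\le1$. For $p\le C_1n$, it is at most $6d+2$ times the $p$-adic valuation of ${\rm lcm}(1,\ldots,C_1n)$. Hence
$$
m^{2qn}(\delta d_n^d)^6\,{\rm lcm}(1,\ldots,C_1n)^{6d+2}=e^{O(n)}
$$
is a common denominator of the $b_k$ with $k<n-3d$.
\end{proof}

\subsection{Proof of Proposition~\ref{propfactor}}

Consider two commuting differential automorphisms of $\Qbar((z))[\log x]$. The first one, $\sigma$, multiplies $z$ by $e^{2i\pi/q}$ and fixes $\log x$. The second one, $\tau$, fixes $z$ and adds $1$ to $\log x$. Both multiply $Y$ by a constant matrix, so they preserve $R$. An element of $R$ fixed by both lies in $\calE[1/x]$.

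Since $R$ is regular, the greatest common divisor of the divisors of $f$ and $g$ defines an invertible ideal $\mathfrak a$, which is stable under $\sigma$ and $\tau$. By Lemma~\ref{lemring}, $\mathfrak a^m=HR$ for some $m\ge1$ and $H\in R$. The quotient $\tau(H)/H$ is a unit, so it does not involve $\log x$. Comparing leading coefficients in $\log x$, we see that it equals $1$. After replacing $H$ by $\prod_{j=0}^{q-1}\sigma^j(H)$ and $m$ by $mq$, we have $H\in\calE[1/x]$. Multiplying $H$ by a monomial in $x$, we may assume that $H\in\calE$ and $H(0)=1$. Then $h=H^{1/m}$ is an $E$-function by Lemma~\ref{lemroot}.

Write $f=cx^af_0$ with $f_0(0)=1$. The element $f_0^m/H$ of $R$ is fixed by $\sigma$ and $\tau$ and takes the value $1$ at $0$, so it lies in $\calE$. It generates $(f\mathfrak a^{-1})^m$, and Lemma~\ref{lemroot} yields $f/h\in\calE$. Likewise $g/h\in\calE$. Coprimality follows from the definition of $\mathfrak a$. \qed

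\section{Zeros close to a ray}\label{secray}

We keep the notation of \S\ref{secfactor}. Theorem~\ref{thmain} rests on the following result.

\begin{theo}\label{thcoprime}
If $f_1,f_2\in R\cap\calE$ are coprime in $R_K$, their common zeros form a sparse set.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{thmain}]
Take $h$ as in Proposition~\ref{propfactor}, and apply Theorem~\ref{thcoprime} to $(f/h)^m$ and $(g/h)^m$. By the results of Beukers recalled in the introduction, the algebraic common zeros are removed upon multiplying $h$ by a polynomial.
\end{proof}

We first note that a non-zero $E$-function $f$ has a bounded number of zeros, counted with multiplicities, in any disc of radius $1$. Indeed $f$ satisfies a monic differential equation, of order $\mu$ say, whose coefficients are bounded for $|x|\ge1$. Let $|\xi|\ge5$ and scale $f$ so that $\max_{j<\mu}|f^{(j)}(\xi)|=1$. Gronwall's lemma bounds $|f|$ from above on $|x-\xi|\le4$, and Cauchy's inequalities bound its maximum on $|x-\xi|\le1$ from below. Jensen's formula concludes.

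\medskip

Fix $\theta\in\R$, and let $B=\C[z^{\pm1},\Phi]$ and $\F={\rm Frac}\,B$. Summation in a direction close to $\theta$ is a homomorphism of differential rings \cite[Chapter~7]{vdps}. It identifies $B$ with a ring of holomorphic functions on $\Sigma=\{|\arg x-\theta|\le\pi/3,\ |x|\ge r_0\}$, each of which is asymptotic to its series. In particular, every non-zero $b\in B$ satisfies, for some $C$,
\begin{equation}\label{eqsize}
|x|^{-C}\le|b(x)|\le|x|^C\qquad(x\in\Sigma,\ |x|\mbox{ large}).
\end{equation}
Looking along a generic ray, we see that the $e^{\beta x}$ are linearly independent over $B$. On $\Sigma$, the matrices $Y$ and $\Phi e^{\Delta x}$ differ by a constant invertible factor. Hence $\C\otimes R$ is a group ring:
\begin{equation}\label{eqgroupring}
\C\otimes_{\Qbar}R=\bigoplus_{\beta\in\Lambda}Be^{\beta x}=B[\Lambda].
\end{equation}
The Laurent polynomial ring $\F[\Lambda]$ is a localization of $\C\otimes R_K$. So the functions $f_1,f_2$ of Theorem~\ref{thcoprime} are coprime in $\F[\Lambda]$.

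Put $w(\beta)={\rm Re}(\beta e^{i\theta})$, and let $\alpha_1,\ldots,\alpha_n$ be a basis of $\Lambda_\theta=\{\beta\in\Lambda,\ w(\beta)=0\}$. Let $Z$ be the set of common zeros of $f_1$ and $f_2$ in $\Sigma$ that lie in a sufficiently narrow open sector bisected by $\theta$.

\begin{lem}\label{lemface}
There exist $\varepsilon>0$ and non-zero $P,Q\in B[y_1,\ldots,y_n]$, coprime in $\F[y_1,\ldots,y_n]$, with the following properties. Any $\xi\in Z$ lies at distance $O(\log|\xi|)$ from the ray $\R_+e^{i\theta}$, and the values of $P$ and $Q$ at $x=\xi$, $y_j=e^{\alpha_j\xi}$ are $O(e^{-\varepsilon|\xi|})$. Moreover $Z$ is finite if $n\le1$.
\end{lem}

\begin{proof}
At a large zero $\xi$ of $f_1$, two terms of its expansion \eqref{eqgroupring} have comparable sizes. By \eqref{eqsize} we get ${\rm Re}((\beta-\beta')\xi)=O(\log|\xi|)$ for one of finitely many pairs $\beta\ne\beta'$. In a narrow sector this gives the first assertion.

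For non-zero $U\in\F[\Lambda]$, let ${\rm in}(U)$ be the sum of the terms of $U$ on which $w$ is maximal. Let $U_\theta\in\F[\Lambda_\theta]$ be ${\rm in}(U)$ divided by one of the exponentials occurring in it. If $U$ lies in the ideal of $B[\Lambda]$ generated by $f_1$ and $f_2$, it vanishes on $Z$. Then $U_\theta(\xi)$ is exponentially small for $\xi\in Z$.

We claim that these $U_\theta$ have no common non-unit factor in $\F[\Lambda_\theta]$. Let $s$ be the rank of $\Lambda$, and let $I=(f_1,f_2)\subset\F[\Lambda]$; denominators in $B$ play no role here. If $s\le1$, then $I$ is the unit ideal and the claim is clear. Otherwise, let $V_D$ be the $\F$-span of the monomials in a box of side $D$ of $\Lambda\simeq\Z^s$. Since $\F[\Lambda]/I$ has Krull dimension at most $s-2$, the space $I\cap V_D$ has codimension $O(D^{s-2})$ in $V_D$. The forms ${\rm in}(U)$ with $U\in I\cap V_D$ span a subspace of $V_D$ of the same dimension. But the multiples of a non-unit have codimension $\gg D^{s-1}$ in $V_D$. This proves the claim.

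Take for $P$ one of the $U_\theta$, and for $Q$ a non-zero $\Z$-linear combination of them that is divisible by no irreducible factor of $P$. Put $y_j=e^{\alpha_jx}$. Monomials in the $y_j$ have size $|\xi|^{O(1)}$ on $Z$, so we may assume that $P$ and $Q$ are polynomials in $y$, divisible by no $y_j$. They have the required properties.

If $n\le1$, the ideal of $B[y]$ generated by $P$ and $Q$ contains a non-zero element of $B$. This element is exponentially small on $Z$, so $Z$ is finite by \eqref{eqsize}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thfinite}]
Let $f_1=(f/h)^m$ and $f_2=(g/h)^m$ be as in Proposition~\ref{propfactor}, and fix $\theta$. Each term in the expansion \eqref{eqgroupring} of $f$ solves the minimal equation of $f$, so $f\in B[\Lambda\cap\calV]$. Grade $B[\Lambda]$ by the torsion-free group $\Lambda/(\Lambda\cap\calV)$. As a factor of the homogeneous element $f^m$, the function $f_1$ is homogeneous. It therefore lies in $B[\Lambda\cap\calV]$ up to an exponential factor, and so does $f_2$.

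The proof of Lemma~\ref{lemface} now applies with $\Lambda\cap\calV$ in place of $\Lambda$. By the assumption on $\calV$ we have $n\le1$, so $Z$ is finite. Finitely many of the narrow sectors cover all directions, and the theorem follows.
\end{proof}

By the same covering argument, Theorem~\ref{thcoprime} follows from the next proposition, which we prove in \S\ref{seccount}.

\begin{prop}\label{propcount}
The set $Z$ is sparse.
\end{prop}

\section{A functional transcendence statement}\label{secfunc}

We keep $B$, $\F$ and $\alpha=(\alpha_1,\ldots,\alpha_n)$ as in \S\ref{secray}. Let $P,Q\in\F[y_1,\ldots,y_n]$ be any non-zero coprime polynomials. Denote by $\calM\subset\Z^n$ the set of non-zero differences of two exponent vectors of $P$, or of two exponent vectors of $Q$. Denote by $\calL$ the finite set of linear forms in $k=(k_1,\ldots,k_n)$ of the shape
\begin{equation}\label{eqforms}
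b\cdot k\qquad\mbox{or}\qquad(b_2\cdot\alpha)(b_1\cdot k)-(b_1\cdot\alpha)(b_2\cdot k),
\end{equation}
where $b,b_1,b_2\in\calM$ and $b_1,b_2$ are linearly independent.

\begin{prop}\label{propfunc}
Let $\Omega$ be an algebraically closed differential extension of $\F$ with field of constants $\C$. Let $y\in(\Omega^*)^n$ and $\kappa\in\Omega^n$ satisfy
$$
P(y)=Q(y)=0,\qquad y_j'/y_j+\kappa_j'=\alpha_j\quad(1\le j\le n),\qquad{\rm trdeg}_\C\,\C(\kappa)\le1.
$$
Then $\kappa'\ne0$, and $\ell(\kappa')=0$ for some $\ell\in\calL$.
\end{prop}

We use four classical facts, in which $K_1\subset\Omega$ is a differential subfield containing $\C$.
\begin{itemize}
\item[(F1)] Let $\eta_1,\ldots,\eta_s\in\Omega^*$ have logarithmic derivatives in $K_1$. If they are linearly dependent over $K_1$, then $\eta_i/\eta_j\in K_1$ for some $i\ne j$. (Differentiate a shortest relation.)
\item[(F2)] On an algebraic curve in characteristic zero, a differential $d\eta/\eta$ is exact only if it is zero. (Consider residues.)
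\item[(F3)] If $\eta_i\neq0$ and $\eta_i'=u_i'\eta_i$ for $1\le i\le s$, and if the $u_i'$ are linearly independent over $\Q$, then $\C(u,\eta)$ has transcendence degree greater than $s$ over $\C$ (Ax \cite[Theorem~3]{ax}).
\item[(F4)] If $y_j'/y_j+\kappa_j'\in K_1$ for $1\le j\le n$, and $K_1(y,\kappa)$ has transcendence degree less than $n$ over $K_1$, then $y^b$ is algebraic over $K_1$ for some non-zero $b\in\Z^n$ (Rosenlicht \cite[Theorem~1 and Proposition~4]{rosenlicht}).
\end{itemize}

Let $\mathfrak k$ be an algebraic closure of $\C(\log x)$. We embed the algebraic closure $\Fbar$ of $\F$ in the field of Puiseux series in $1/x$ over $\mathfrak k$, and write $O(1/x)$ for a series of order at least $1$.

\begin{lem}\label{lemB}
\begin{enumerate}
\item[$(a)$] The ring $B$ has no non-trivial differential ideal.
\item[$(b)$] For any $\eta\in\Fbar^*$ we have $\eta'/\eta=O(1/x)$.
\item[$(c)$] Let $u\in\Fbar$ and $\eta\in\Fbar^*$ satisfy $\eta'=u'\eta$. Then $u'$ is algebraic over $\C(x)$. If $u$ itself is algebraic over $\C(x)$, then $u$ is constant.
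\end{enumerate}
\end{lem}

\begin{proof}
$(a)$ By \eqref{eqgroupring}, a proper differential ideal of $B$ generates a proper differential ideal of $\C\otimes R$. The latter meets $\C[z^{\pm1}]$ in $\{0\}$. It therefore remains proper in the Picard--Vessiot ring over $\C(z)$, so it is zero.

$(b)$ The derivation $x\,d/dx$ preserves $\mathfrak k$, so it does not decrease the order of a series.

$(c)$ Let $\mathbb E={\rm Frac}(\C\otimes R)$. Consider the $\Q$-vector space of all $u'$, where $u,\eta\in\overline{\mathbb E}$ satisfy $\eta'=u'\eta$ and $\eta\neq0$. By (F3) it is finite-dimensional, hence countable. It is stable under all extensions to $\overline{\mathbb E}$ of the elements of $G(\C)$. So each coefficient of the minimal polynomial of $u'$ over $\mathbb E$ has a countable orbit. Its stabilizer is a closed subgroup of countable index in the connected group $G(\C)$, that is, the whole group. These coefficients therefore lie in $\C(z)$.

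Assume now that $u$ is algebraic over $\C(x)$. Since $G$ is connected, the minimal polynomial of $u$ over $\F$ has coefficients in $\C(z)$. Each of its roots $u_i$ satisfies $u_i'=\eta_i'/\eta_i$ for some $\eta_i\in\Fbar^*$. For any $z_0\in\C\cup\{\infty\}$, expansion at $z_0$ embeds $\F$, and then $\Fbar$, in a field of Puiseux series. The coefficients are in $\C$ if $z_0\ne0,\infty$, and in $\mathfrak k$ otherwise; for finite $z_0$ we use here that $B\subset\C\otimes R$. In this field $d\eta_i/\eta_i$ has at most a logarithmic pole, so the algebraic function $u_i$ has no pole. The coefficients of the minimal polynomial are thus rational functions of $z$ without poles, and $u$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propfunc}]
Let $\Lambda'=\{b\in\Z^n,\ y^b\in\Fbar\}$. For non-zero $b\in\Lambda'$, Lemma~\ref{lemB}$(b)$ gives
\begin{equation}\label{eqslope}
(b\cdot\kappa)'=b\cdot\alpha-(y^b)'/y^b=b\cdot\alpha+O(1/x)\in\Fbar^*.
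\end{equation}
Since $P$ and $Q$ are coprime, $\Fbar(y)$ has transcendence degree at most $n-2$ over $\Fbar$. So (F4) provides a non-zero $b_0\in\Lambda'$. By \eqref{eqslope}, $t=b_0\cdot\kappa$ is not constant. Hence $\kappa'\ne0$, and all $\kappa_j$ are algebraic over $\C(t)$. The algebraic closure $K_1$ of $\Fbar(t)$ is a differential field, and it contains the $\kappa_j$ and the $y_j'/y_j$.

Let us check that $\eta=y^b\in K_1$ implies $b\in\Lambda'$. We may assume that $t$ is transcendental over $\Fbar$. The derivation $\partial_t$ of $K_1$ over $\Fbar$ commutes with the given one, because $t'\in\Fbar$. Applying it to $\eta'/\eta+(b\cdot\kappa)'=b\cdot\alpha$, we find that $\partial_t\eta/\eta+\partial_t(b\cdot\kappa)$ is a constant. So $d\eta/\eta$ is exact on a curve over $\Fbar$, and $\eta\in\Fbar$ by (F2).

Now group the terms of $P(y)$ and of $Q(y)$ according to the class of their exponent modulo $\Lambda'$. By (F1), each partial sum vanishes. Hence $P$ and $Q$ vanish at $(y_1\tau_1,\ldots,y_n\tau_n)$ for every $\tau\in(\Omega^*)^n$ such that $\tau^b=1$ for all $b\in\calM\cap\Lambda'$. Their common zero locus has codimension at least $2$, so $\calM\cap\Lambda'$ contains two linearly independent vectors $b_1,b_2$.

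Put $t_i=b_i\cdot\kappa$, $\beta_i=b_i\cdot\alpha$ and $\varrho=t_2'/t_1'\in\Fbar$. If $\varrho$ is constant, it equals $\beta_2/\beta_1$ by \eqref{eqslope}, which is the desired conclusion. Assume that it is not. Both $t_2$ and $\varrho$ are algebraic over $\C(t_1)$, so $t_1,t_2$ are algebraic over $\C(\varrho)$ and lie in $\Fbar$. Lemma~\ref{lemB}$(c)$ then applies to $u_i=\beta_ix-t_i$ and $\eta_i=y^{b_i}$. Its first part shows that $\varrho$ is algebraic over $\C(x)$, and hence so are the $t_i$ and the $u_i$. Its second part shows that the $u_i$ are constant. Then $\varrho$ is constant, a contradiction.
\end{proof}

\section{Proof of Proposition~\ref{propcount}}\label{seccount}

Suppose that $Z$ is not sparse; in particular $n\geq2$. For every $\nu\in\N$ there is then a real number $r\ge\nu+3$ such that, with $L=\log r$, at least $L^\nu$ points of $Z$ satisfy $r\le|\xi|\le2r$.

From now on $r$, $L$ and the objects built from them depend on $\nu$, whereas constants denoted by $C$, $C_i$ or implied by $O(\cdot)$ do not. To avoid extracting subsequences, we fix a non-principal ultrafilter on $\N$. Each assertion is meant to hold for all $\nu$ in some member of it. We use the following terms.
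\begin{itemize}
\item A finite set $S$ is {\em large} if $\#S\ge L^C$ for every $C$.
\item A polynomial is {\em tame} if it has integer coefficients, and if its degree and the logarithm of its height are at most $L^C$ for some $C$.
\item A number is {\em negligible} if its modulus is at most $\exp(-L^C)$ for every $C$. A function is {\em negligible on $S$} if its maximum modulus on $S$ is negligible.
\item A function is {\em substantial on $S$} if, for some $C$, its modulus is at least $\exp(-L^C)$ at all points of $S$ with at most $L^C$ exceptions.
\end{itemize}
On a large set, no function is both negligible and substantial. If a large set is divided into $L^{O(1)}$ parts, the biggest part is large.

\subsection{Generic points of large sets}

\begin{lem}\label{lemgeneric}
Let $d$ be fixed, and let $S\subset\C^d$ be a large set of points with coordinates bounded by $\exp(L^{O(1)})$. After replacing $S$ by a large subset, there exist a point $\omega\in\C^d$ at a negligible distance from $S$, a set $J\subset\{1,\ldots,d\}$, and tame polynomials $M_j$ $(j\notin J)$, with the following properties.
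\begin{enumerate}
\item[$(a)$] The $\omega_i$ with $i\in J$ are algebraically independent over $\Q$. The polynomial $M_j$ involves only $X_j$ and the $X_i$ with $i\in J$, $i<j$. It vanishes at $\omega$, and $\partial M_j/\partial X_j$ does not.
\item[$(b)$] A tame polynomial $U$ is negligible on $S$ if $U(\omega)=0$, and substantial on $S$ otherwise.
\item[$(c)$] If $U$ is tame and $U(\omega)\in\Qbar$, then $U(\omega)$ is a root of a non-zero tame polynomial.
\end{enumerate}
\end{lem}

\begin{proof}
Call $I\subset\{1,\ldots,d\}$ dependent if some non-zero tame polynomial in $X_I=(X_i)_{i\in I}$ is negligible on $S$. Passing to a large subset of $S$ can only create new dependent sets. After doing so finitely many times, we may assume that it creates no more.

If $I$ is independent, then every non-zero tame $U$ in $X_I$ is substantial on $S$. Otherwise, let $c_\nu$ be the largest integer such that $|U|<\exp(-L^{c_\nu})$ at more than $L^{c_\nu}$ points of $S$. Then $c_\nu$ exceeds every constant, so these points form a large set on which $U$ is negligible, a contradiction.

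We build $J$ by examining $j=1,\ldots,d$ in turn and keeping $j$ whenever independence is preserved. For $j\notin J$ we get a non-zero tame $M_j$, in the variables allowed by $(a)$, that is negligible on $S$. Its irreducible factors in $\Z[X]$ are tame, by Gel'fond's inequality. At each point of $S$, one of the non-constant factors has modulus at most $|M_j|^{1/\deg M_j}$. After shrinking $S$ we may thus assume that $M_j$ is irreducible. It involves $X_j$, because $J$ is independent. The resultant in $X_j$ of $M_j$ and $\partial M_j/\partial X_j$ is a non-zero tame polynomial in $X_J$, and it is a combination of these two polynomials with tame coefficients. After removing $L^{O(1)}$ points, we therefore have $|\partial M_j/\partial X_j|\ge\exp(-L^C)$ on $S$.

Let $s\in S$. Move its coordinates $s_J$ by at most $\exp(-L^\nu)$ so that they become algebraically independent. A polynomial $M$ in one variable has a root within $(\deg M)|M(t)/M'(t)|$ of any point $t$. So we can then move the other coordinates by a negligible amount, uniformly in $s$, to reach a common zero $s'$ of the $M_j$.

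The ideal of relations of $s'$ over $\Q$ is determined by a maximal ideal of the algebra $\Q(X_J)[X_j,\ j\notin J]/(M_j,\ j\notin J)$, which has dimension $L^{O(1)}$ over $\Q(X_J)$. Shrinking $S$ once more, we may assume that this ideal does not depend on $s$. Let $\omega$ be one of the points $s'$. Then $(a)$ holds. If $U$ is tame and $U(\omega)=0$, then $U(s')=0$ for all $s$, so $U$ is negligible on $S$.

For any tame $U$, eliminate the $X_j$ with $j\notin J$ from $T-U$ by taking successive resultants with the $M_j$. This gives a non-zero tame polynomial $N_U(X_J,T)$ such that $N_U(s'_J,U(s'))=0$ for all $s$. If $U(\omega)$ is algebraic, it is a root of every coefficient of $N_U$ viewed as a polynomial in $X_J$, which proves $(c)$. If $U(\omega)\ne0$, then no $U(s')$ is zero, and dividing by a power of $T$ we may assume that $N_U(X_J,0)\ne0$. This polynomial is substantial on $S$, and $|N_U(s'_J,0)|\le\exp(L^{O(1)})\,|U(s')|$. Hence $U$ is substantial on $S$.
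\end{proof}

\subsection{The points attached to the zeros}

A disc of radius $L^2$ contains $O(L^4)$ points of $Z$. So there is a large set of points $\xi\in Z$, with $r\le|\xi|\le2r$, whose mutual distances are at least $L^2$. By Lemma~\ref{lemface} we have ${\rm Re}(\alpha_j\xi)=O(L)$, and we can choose $k(\xi)\in\Z^n$ such that
$$
|\alpha_j\xi-2i\pi k_j(\xi)|\le C_0L\qquad(1\le j\le n).
$$
For fixed non-zero $b\in\Z^n$ we have $b\cdot\alpha\neq0$, so the integers $b\cdot k(\xi)$ are pairwise distinct. Let $\calL$ be the set \eqref{eqforms} attached to the polynomials $P,Q$ of Lemma~\ref{lemface}. Since $b_1\cdot\alpha$ and $b_2\cdot\alpha$ are linearly independent over $\Q$, every $\ell\in\calL$ also takes pairwise distinct values at the $k(\xi)$.

Let $a$ be the list formed by $x$, $z$, $1/z$ and the entries of $\Phi$, so that $B=\C[a]$. These series have algebraic coefficients. Hence the ideal of relations of $a$ over $\C$ is generated by finitely many polynomials over $\Qbar$. Moreover $a'=\phi(a)$ for a polynomial map $\phi$ over $\Qbar$. Write each non-zero coefficient of $P$ and $Q$ as a polynomial in $a$. Let $c$ be the finite list formed by $2i\pi$, the $\alpha_j$, and the complex coefficients of all the polynomials in $a$ just mentioned. All these polynomials, as well as $P$ and $Q$, are now fixed polynomials with {\em integer} coefficients in the variables $X=(k,y,a,c)$.

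We view polynomials in $X$ as functions of $(x,k)\in\C^{1+n}$ through the map
$$
\Theta(x,k)=\big(k,\ (e^{\alpha_jx-2i\pi k_j})_{1\le j\le n},\ a(x),\ c\big).
$$
It is holomorphic and bounded by $e^{O(L)}$ on
$$
\calD=\Big\{(x,k),\ \ |x-\tfrac32re^{i\theta}|\le\tfrac65r,\ \ |\alpha_jx-2i\pi k_j|\le2C_0L\ \ (1\le j\le n)\Big\},
$$
which is a polydisc in suitable linear coordinates. We write $\lambda\calD$ for the concentric polydisc scaled by $\lambda$. The points $(\xi,k(\xi))$ lie in $\frac12\calD$. The operators $\partial/\partial x$ and $\partial/\partial k_j$ are induced by derivations $\delta_0$ and $\delta_j$ of $\Z[X]$, defined by
$$
\delta_0a=\phi(a),\qquad\delta_0y_j=\alpha_jy_j,\qquad\delta_jk_j=1,\qquad\delta_jy_j=-2i\pi y_j,
$$
all other variables being sent to $0$. Here $\alpha_j$ and $2i\pi$ stand for the corresponding variables in $c$.

We apply Lemma~\ref{lemgeneric} to the set $S$ of the points $\Theta(\xi,k(\xi))$, which we identify with the points $(\xi,k(\xi))$. Write $\omega=(k^*,y^*,a^*,c^*)$. By part $(b)$ of that lemma, Lemma~\ref{lemface} and \eqref{eqsize}, the following holds.
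\begin{itemize}
\item The vector $c^*-c$ is negligible. The algebraic entries of $c$ are unchanged in $c^*$, because their minimal polynomials vanish on $S$, hence at $\omega$. We denote by $\varpi\ne0$ the entry of $c^*$ that corresponds to $2i\pi$.
\item The point $a^*$ satisfies all the relations of $a$, and $P(\omega)=Q(\omega)=0$.
\item Neither the $y_j$ nor the non-zero coefficients of $P\in B[y]$ vanish at $\omega$.
\end{itemize}
Let $P^*,Q^*\in B[y]$ be obtained from $P,Q$ by replacing $c$ with $c^*$. Having the same exponent vectors as $P,Q$, and being coprime, amounts to the non-vanishing of finitely many coefficients and resultants. These depend polynomially on $c^*$, which is close to $c$. Hence $P^*,Q^*$ are coprime in $\F[y]$ and give rise to the same set $\calL$.

\begin{lem}\label{lemtransc}
If $\ell\in\calL$, or if $\ell$ is a coordinate $k_j$, then $\ell(k^*)$ is transcendental.
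\end{lem}

\begin{proof}
Otherwise $M(\ell(k^*))=0$ for a non-zero tame $M$, by Lemma~\ref{lemgeneric}$(c)$. Then $M(\ell(k))$ is negligible on $S$. Its values there lie in a fixed number field and have logarithmic height $L^{O(1)}$, so they are zero by Liouville's inequality. This is impossible, since $\ell$ is injective on the large set $S$.
\end{proof}

The $k_j$ come first in the list $X$. After renumbering them, we may assume that those indexed by $J$ are $k_1,\ldots,k_m$, where $m\ge1$ by Lemma~\ref{lemtransc}. For $m<l\le n$, the polynomial $M_l$ involves only $k_1,\ldots,k_m$ and $k_l$. Its values on $S$ are negligible integers, so it vanishes on $S$. Put $\Gamma=\prod_{l=m+1}^n\delta_lM_l$, so that $\Gamma(\omega)\ne0$, and define
$$
D_0=\delta_0,\qquad D_\mu=\Gamma\delta_\mu-\sum_{l=m+1}^n\frac{\Gamma}{\delta_lM_l}(\delta_\mu M_l)\,\delta_l\quad(1\le\mu\le m).
$$
These derivations have tame coefficients, and they annihilate $M_{m+1},\ldots,M_n$.

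\subsection{An auxiliary function}

The next lemma is the heart of the proof.

\begin{lem}\label{lemrank}
Let $U,V$ be tame polynomials that vanish at $\omega$, and let $0\le\mu,\mu'\le m$. Then $W=D_\mu U\,D_{\mu'}V-D_{\mu'}U\,D_\mu V$ vanishes at $\omega$.
\end{lem}

\begin{proof}
Assume that $W(\omega)\ne0$. The derivations
$$
E_1=(D_{\mu'}V)D_\mu-(D_\mu V)D_{\mu'},\qquad E_2=(D_\mu U)D_{\mu'}-(D_{\mu'}U)D_\mu
$$
satisfy $E_1U=E_2V=W$ and $E_1V=E_2U=0$. Let $\Xi\in\Z[k_1,\ldots,k_m]$ be the product, for $m<l\le n$, of the leading coefficients of the $M_l$ with respect to $k_l$.

By Lemma~\ref{lemgeneric}$(b)$, both $W$ and $\Xi$ are substantial on $S$. So there are a large subset $S'\subset S$ and an integer $H$, with $L\le H\le L^{O(1)}$, such that $\Xi\ne0$ and $|W|\ge e^{-H}$ on $S'$. We take $H$ so big that $U$, $V$, the $k_j$ and the coefficients of $E_1,E_2$ are bounded by $e^H$ on $\calD$.

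Let $T\le L^{O(1)}$ be an integer to be chosen below, and put $N=TH^2$. Consider the polynomials
$$
\Psi=\sum_{0\le i,j<T}p_{ij}(k_1,\ldots,k_m)\,U^iV^j,
$$
where the $p_{ij}$ have degree less than $T$ in each variable, and integer coefficients of modulus at most $e^T$. There are $T^{m+2}$ coefficients, and $|\Psi|\le e^{O(TH)}$ on $\calD$. Let $\Psi_N\in\C[x,k]$ be the Taylor polynomial of $\Psi\circ\Theta$, of total degree less than $N$, at the centre of $\calD$. Then $|\Psi-\Psi_N|\le e^{O(TH)}(3/4)^N$ on $\frac34\calD$.

To a holomorphic function $\psi$ on $\frac34\calD$ we attach the vector
$$
v(\psi)=\big(E_1^iE_2^j\psi(s)\big)_{0\le i,j<T,\ s\in S'},
$$
measured with the supremum norm. Cauchy's inequalities give $\|v(\psi)\|\le e^{O(TH)}\sup|\psi|$. Since $TH=o(N)$ and $\log(4/3)>1/4$, we get
\begin{equation}\label{eqtaylor}
\|v(\Psi_N)\|\le e^N,\qquad\|v(\Psi-\Psi_N)\|\le e^{-N/4}.
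\end{equation}

The vectors $v(\Psi_N)$ lie in a space of small dimension. Indeed, division by $M_{m+1},\ldots,M_n$ shows that $\Xi^N\Psi_N$ is congruent, modulo these polynomials, to a polynomial $\Pi$ of degree less than $\deg M_l$ in each $k_l$ with $l>m$, and of degree at most $L^{O(1)}N$ in $x,k_1,\ldots,k_m$. These $M_l$ vanish on $S'$ and are annihilated by $E_1$ and $E_2$. Hence $v(\Psi_N)=v(\Pi/\Xi^N)$, where the right-hand side is computed from germs at the points of $S'$. All the $v(\Psi_N)$ therefore lie in one complex vector space of dimension $\varrho\le L^{C_1}N^{m+1}$, where $C_1$ does not depend on $T$.

In this space, the ball of radius $e^N$ is covered by at most $(3e^{2N})^{2\varrho}\le e^{5N\varrho}$ balls of radius $e^{-N}$. On the other hand, there are at least $\exp(T^{m+3})$ choices of coefficients in $[0,e^T]$. We take $T=\lceil6L^{C_1}H^{2m+4}\rceil$, so that
$$
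5N\varrho\le5L^{C_1}H^{2m+4}T^{m+2}<T^{m+3}.
$$
Two choices then fall in the same ball. Their difference is a family $(p_{ij})\ne0$ for which, by \eqref{eqtaylor}, $\|v(\Psi)\|\le2e^{-N}+e^{-N/4}$.

Choose $(i,j)$ with $p_{ij}\ne0$ and $i+j$ minimal. By Leibniz's rule, the tame polynomial
$$
E_1^iE_2^j\Psi-i!\,j!\,W^{i+j}p_{ij}
$$
belongs to the ideal $(U,V)$. It vanishes at $\omega$, so it is negligible on $S$. On $S'$ we deduce
$$
|p_{ij}|\le2e^{2TH-N/4}<1.
$$
The values of $p_{ij}$ on $S'$ are integers, so they are all zero. But $p_{ij}(\omega)\ne0$, since $k_1^*,\ldots,k_m^*$ are algebraically independent. Hence $p_{ij}$ is substantial on $S$, and this is a contradiction.
\end{proof}

\subsection{Construction of a derivation}

By Lemma~\ref{lemrank}, the matrix $(D_\mu M_j(\omega))$, where $0\le\mu\le m$ and $j$ runs through {\em all} indices outside $J$, has rank at most $1$. Let $E=\Q(\omega)$. The space
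$$
\mathcal T=\Big\{\lambda\in E^{m+1},\ \ \sum_{\mu=0}^m\lambda_\mu D_\mu M_j(\omega)=0\mbox{ for all }j\notin J\Big\}
$$
has dimension at least $m$. By Lemma~\ref{lemgeneric}$(a)$, each $\lambda\in\mathcal T$ defines a derivation $\partial$ of $E$ such that $\partial\omega_i=\sum_\mu\lambda_\mu(D_\mu X_i)(\omega)$ for every $i$. In particular,
\begin{equation}\label{eqderiv}
\partial c^*=0,\quad\ \partial a^*=\lambda_0\phi(a^*),\quad\ \frac{\partial y_j^*}{y_j^*}+\varpi\,\partial k_j^*=\lambda_0\alpha_j,\quad\ \partial k_\mu^*=\lambda_\mu\Gamma(\omega)\ \ (1\le\mu\le m).
\end{equation}

\begin{lem}\label{lemderiv}
Let $\lambda\in\mathcal T$ be non-zero, and let $E_0$ be the field of constants of $\partial$. If $E_0(k^*)$ has transcendence degree at most $1$ over $E_0$, then $\partial k^*\ne0$, and $\partial\ell(k^*)=0$ for some $\ell\in\calL$.
\end{lem}

\begin{proof}
The field $E_0$ is a subfield of $\C$ that contains $c^*$ and is algebraically closed in $E$. So $E\otimes_{E_0}\C$ is a domain. Let $\Omega$ be an algebraic closure of its fraction field, endowed with the $\C$-linear extension of $\partial$. Its field of constants is $\C$.

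If $\lambda_0\ne0$, we rescale $\partial$ so that $\lambda_0=1$. Then $a\mapsto a^*$ defines a homomorphism of differential $\C$-algebras $B\to\Omega$. It is injective by Lemma~\ref{lemB}$(a)$, so it extends to $\F$. By \eqref{eqderiv}, Proposition~\ref{propfunc} applies to $P^*$, $Q^*$, $y^*$ and $\kappa=\varpi k^*$, and gives the result.

If $\lambda_0=0$, then $\partial k_\mu^*\ne0$ for some $\mu\le m$, and we rescale $\partial$ so that $\partial k^*_\mu=1$. The algebraic closure $K_1$ of $\C(k_\mu^*)$ in $\Omega$ is a differential field that contains the $k_j^*$ and the $\partial y_j^*/y_j^*$. Since $\partial a^*=0$, the equality $P(\omega)=0$ is a non-trivial linear relation, with constant coefficients, between monomials in $y^*$. By (F1) we have $(y^*)^b\in K_1$ for some $b\in\calM$. Then \eqref{eqderiv} and (F2) give $\partial(b\cdot k^*)=0$.
\end{proof}

We can now conclude. The vector $(1,0,\ldots,0)$ does not belong to $\mathcal T$, since it would give $\partial k^*=0$, contrary to Lemma~\ref{lemderiv}. The projection $\lambda\mapsto(\lambda_1,\ldots,\lambda_m)$ from $\mathcal T$ to $E^m$ is therefore injective, hence bijective. So we may prescribe the vector $u=(\partial k_1^*,\ldots,\partial k_m^*)$ arbitrarily.

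For $\ell\in\calL$, the number $\ell(k^*)$ is algebraic over $\Q(k_1^*,\ldots,k_m^*)$, and it is transcendental by Lemma~\ref{lemtransc}. Hence $\partial\ell(k^*)$ is a non-zero $E$-linear form in $u$. Choose a non-zero $u\in\Q^m$ at which none of these finitely many forms vanishes. Then $m-1$ independent rational linear combinations of $k_1^*,\ldots,k_m^*$ are constants, so Lemma~\ref{lemderiv} applies. It gives $\partial\ell(k^*)=0$ for some $\ell\in\calL$, a contradiction.

This proves Proposition~\ref{propcount}, and with it Theorems~\ref{thcoprime} and~\ref{thmain}. \qed

\section{Quotients, multiple zeros and Bessel functions}\label{secappl}

\begin{lem}\label{lemfew}
A non-zero $E$-function $f$ whose zeros form a sparse set is the product of a unit and an element of $\Qbar[x]$.
\end{lem}

\begin{proof}
The multiplicities of the zeros are bounded, so Hadamard's theorem gives $f=e^{\gamma x}\varphi$ with $\varphi$ entire of order $0$. On a suitable ray, a single term $be^{\beta x}$ dominates the expansion \eqref{eqgroupring} of $f$. By \eqref{eqsize}, $|\varphi(x)|$ equals $|e^{(\beta-\gamma)x}|$ on this ray up to a factor $|x|^{O(1)}$. Since $\varphi$ has order $0$, its growth there is at most polynomial. By the Phragmén--Lindelöf principle, $\varphi$ is a polynomial. Finally $f'/f\in\C(x)\cap\Qbar((x))=\Qbar(x)$, so $\gamma$ and the roots of $\varphi$ are algebraic.
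\end{proof}

\begin{proof}[Proof of Corollary~\ref{corquo}]
We may assume that $f\ne0$. Let $h$ be given by Theorem~\ref{thmain}.

$(i)$ A zero of $g/h$ is a pole of $f/g$ or a zero of $f/h$. So the zeros of $g/h$ form a sparse set, and Lemma~\ref{lemfew} gives the first assertion. The second one follows by dividing successively by the linear factors of $p$, using \cite[Proposition~4.1]{beukers}.

$(ii)$ Since $g$ does not divide $f$, the factor $g/h$ is not a unit. Hence $h$ is a unit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmult}]
Write $f=pf_0$, where $p\in\Qbar[x]$ and $f_0\in\calE$ has no algebraic zero. Let $M\ge1$ bound the multiplicities of the zeros of $f$. For $0\le j\le M$, let $f_{j+1}$ be the common factor of $f_j$ and $f_j'$ provided by Theorem~\ref{thmain}, with $f_{j+1}=1$ if $f_j$ is constant. No $f_j$ has an algebraic zero, and outside a sparse set we have
$$
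\ord_\xi f_j=\max(\ord_\xi f_0-j,0).
$$
By Lemma~\ref{lemfew}, $f_M$ and $f_{M+1}$ are units.

For $1\le j\le M$, put $g_j=f_{j-1}f_{j+1}/f_j^2$. Outside a sparse set, $\ord_\xi g_j$ equals $1$ if $\ord_\xi f=j$, and $0$ otherwise. Corollary~\ref{corquo}$(i)$ shows that $g_j\in\calE$. The product $\prod_jg_j^j$ equals $f_0f_{M+1}^M/f_M^{M+1}$, so it remains to multiply $g_1$ by $p$ and by a unit.

Under the last assumption of the theorem, Lemma~\ref{lemfew} applies to each $g_j$ with $m\nmid j$. The conclusion follows, since units are $m$-th powers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thbessel}]
Let $f\neq0$ be such an $E$-function, and let $R$ be the ring attached in \S\ref{secfactor} to $f$, $j_\alpha$ and $e^{ix}$. It is enough to show that $j_\alpha$ is prime in $R_K$. Indeed, it then divides $f$ in $R_K$ by Theorem~\ref{thcoprime}, so $f/j_\alpha$ has finitely many poles. None of them is algebraic, because $j_\alpha$ has no algebraic zero \cite{siegel}, and Corollary~\ref{corquo}$(i)$ applies.

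Assume first that $\alpha-1/2\notin\Z$. Bessel's equation then has Galois group ${\rm SL}_2$ \cite{kolchin}. So the action of $G$ on the span of the conjugates of $j_\alpha$ gives a surjection $G\to{\rm SL}_2$. Its kernel is connected, because ${\rm SL}_2$ is simply connected. In $\Kbar[G]$, and in suitable bases over $\Kbar$, the function $j_\alpha$ is the pull-back of a matrix entry. Such an entry is prime in $\Kbar[{\rm SL}_2]$. Hence $j_\alpha$ is prime in $\Kbar[G]$, and therefore in $R_K$.

Assume now that $\alpha-1/2\in\Z$ and $\alpha\ne\pm1/2$. Up to a unit of $R_K$, we have $j_\alpha=e^{2ix}-\varphi(x)$, where $\varphi\in\Qbar(x)$ has a simple zero or a simple pole at some $x_0\ne0$ (see \cite[\S4]{fr}). The group $G$ acts on $e^{2ix}$ through a non-trivial character. We write it as $\chi^N$, with $N\ge1$ and $\chi$ a character with connected kernel. Since $\Kbar\otimes R_K\simeq\Kbar[G]$, there is a unit $\epsilon$ of $R_K$ on which $G$ acts through $\chi$. Then $\epsilon^N=\psi e^{2ix}$ with $\psi\in K^*$. As $\epsilon$ is meromorphic above $x_0$, the order of $\psi$ there is divisible by $N$. The order of $\varphi\psi$ is thus $\pm1$ modulo $N$, and $T^N-\varphi\psi$ is irreducible in $K[T]$. The morphism ${\rm Spec}\,R_K\to{\rm Spec}\,K[\epsilon^{\pm1}]$ has geometrically integral fibres, because $\ker\chi$ is connected. Hence $\epsilon^N-\varphi\psi$ is prime in $R_K$, and so is $j_\alpha$.
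\end{proof}

\medskip

We end with three remarks on the exceptional set in Theorem~\ref{thmain}.

First, let $f,g$ be coprime exponential sums with algebraic coefficients and frequencies. By Theorem~\ref{thcoprime} and Lemma~\ref{lemfew}, each of their common factors in $\calE$ is a polynomial times a unit. If the exceptional set were always finite, Shapiro's conjecture would therefore hold for such sums.

Second, the same argument applies to $e^x-2$ and $U(x,e^{\sqrt2x})$, for any non-zero $U\in\Qbar[X,Y]$. It shows that no common factor of these functions vanishes at $\log2$. If the exceptional set were always empty, we would get $U(\log2,2^{\sqrt2})\ne0$. To our knowledge, the algebraic independence of these two numbers is open.

Third, holonomicity and growth alone cannot give finiteness. The functions $\sin(\pi x)$ and $\sin(\pi\sqrt{2x^2+1})/\sqrt{2x^2+1}$ are entire, of exponential type and holonomic over $\C(x)$. Their common zeros are the integers $x$ such that $2x^2+1$ is a square. By the theory of Pell's equation, the number of those with $|x|\le r$ has the exact order $\log r$.

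\noindent Keywords: $E$-functions, Jossen's conjecture, Common zeros, Differential Galois theory.

\bigskip

\noindent MSC 2020: 11J91, 30C15, 12H05, 33C10.

\end{document}
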